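\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Isom}{{\rm Isom}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\spr}{{\rm spr}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\hM}{\widehat M}
\newcommand{\hf}{\hat f}
\newcommand{\ra}{\rightarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{\bf Transitive Anosov diffeomorphisms of aspherical locally homogeneous manifolds are infra-nil}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a transitive Anosov diffeomorphism of a closed aspherical locally homogeneous manifold, of any dimension, is topologically conjugate to a hyperbolic affine map of an infra-nilmanifold. We also prove that $B\times N$ has no transitive Anosov diffeomorphism if $B$ is closed and either negatively curved or locally symmetric of non-compact type, and $N$ is an arbitrary closed manifold. Transitivity is needed only in the presence of hyperbolic surface factors. Both results rest on an exact formula for the number of points in a fixed point class, which holds on a covering where the unstable bundle is oriented.
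\end{abstract}

\section{Introduction}
A diffeomorphism $f$ of a closed manifold $M$ is Anosov if there is a continuous invariant splitting $TM=E^u\oplus E^s$ such that $Df$ uniformly expands $E^u$ and uniformly contracts $E^s$. Smale \cite{Sm} asked which manifolds carry such a map. The expected answer, known as the Anosov--Smale conjecture, is that $f$ is always topologically conjugate to a hyperbolic affine diffeomorphism of an infra-nilmanifold. This is known when $E^u$ or $E^s$ has rank one \cite{Fr,Nw}, and in the following case.

\begin{theorem}\label{FM}
An Anosov diffeomorphism of a closed aspherical manifold with virtually nilpotent fundamental group is topologically conjugate to a hyperbolic affine diffeomorphism of an infra-nilmanifold.
\end{theorem}

This is the theorem of Franks and Manning \cite{Fr,Ma}, combined with the topological rigidity of infra-nilmanifolds \cite{FH,FQ}. See \cite{Su} for a version that does not refer to the smooth structure, and \cite{Dk} for the reason why affine maps have to be allowed.

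\medskip

For aspherical manifolds, the problem is therefore to exclude all other fundamental groups. Hirsch \cite{Hi} dealt with the polycyclic case by means of infinite cyclic coverings. Yano \cite{Ya} excluded transitive Anosov diffeomorphisms in negative curvature. Gogolev and Lafont \cite{GL} excluded all Anosov diffeomorphisms on the product of a nilmanifold with a negatively curved manifold of dimension at least three, and raised the question of surface factors. Neofytidis extended their theorem to further aspherical factors with finite outer automorphism group \cite{N2}, treated transitive maps on products with rational homology spheres \cite{N1}, and studied the four-dimensional Thurston geometries \cite{N3}. Products of two surfaces were taken up by Zhang \cite{Zh}. To our knowledge, the conjecture has remained open for aspherical locally homogeneous manifolds in general, even for transitive maps, and the results on products all restrict the second factor.

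\medskip

Our main result is that the conjecture holds for transitive Anosov diffeomorphisms of all closed aspherical locally homogeneous manifolds (Corollary~\ref{main}). Transitivity is not needed unless $\mathfrak{sl}_2(\R)$ is an ideal in the Lie algebra of the isometry group of the universal covering. We also remove every restriction on the second factor of a product (Theorem~\ref{products}). If $B$ is negatively curved or locally symmetric of non-compact type and $N$ is any closed manifold, then $B\times N$ has no transitive Anosov diffeomorphism. It has no Anosov diffeomorphism at all unless $B$ is finitely covered by a product of surfaces. We do not exclude non-transitive maps in the remaining cases; the remark at the end of Section~\ref{sec:main} says what is left.

\medskip

Our starting point is the method by which Dekimpe and Dugardein \cite{DD} proved that Nielsen zeta functions on infra-nilmanifolds are rational (see \cite{Te} for infra-solvmanifolds). They show that the signs in the Lefschetz formula are governed by one character, the determinant of the holonomy on the expanded directions. On the covering defined by this character the signs agree, and an unsigned count becomes a Lefschetz number. For an Anosov diffeomorphism the corresponding character is the orientation character of $E^u$, whose effect on the total number of fixed points is classical \cite{Sm,Hi,Ma}. We use it one fixed point class at a time. This gives the exact number of periodic points of $f$ above each periodic point of a quotient system, and we show that a hyperbolic set cannot realize these numbers.

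\section{Anosov diffeomorphisms and their bases}
All manifolds are connected, and $f:M\ra M$ is an Anosov diffeomorphism. We put $u=\dim E^u$ and write $h(Z)$ for the topological entropy of $f$ on a compact invariant set $Z$, with $h=h(M)$. By structural stability we may assume that $f$ is $C^\infty$. Recall that $f$ is transitive if and only if its periodic points are dense. Hence transitivity passes to powers and to lifts to finite coverings.

We need the following results of Smale and Bowen, see \cite[Chapters 18 and 20]{KH}.

\begin{theorem}\label{Bowen}
Let $Y\subseteq M$ be a non-empty locally maximal compact invariant set. After replacing $f$ by a power, the closure of the set of periodic points in $Y$ is a finite disjoint union of locally maximal invariant sets on which $f$ is topologically mixing. We call these the pieces of $Y$. Every invariant measure on $Y$ is carried by the pieces, and each piece $Z$ has the following properties.
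\begin{enumerate}
\item There is a unique measure of maximal entropy $\mu_Z$ on $Z$, and its support is $Z$.
\item $\#(\Fix(f^n)\cap Z)\sim e^{nh(Z)}$, and these sets become equidistributed with respect to $\mu_Z$.
\item For small $\varepsilon>0$ there is a $C$ such that, for all $x\in Z$ and $n\geq 1$,
\[\mu_Z\{y\mid d(f^jx,f^jy)\leq\varepsilon \mbox{ for } 0\leq j<n\}\leq Ce^{-nh(Z)}.\]
\item Given $\varepsilon>0$, for all sufficiently close $y,y'\in Z$ there is a $z\in Z$ whose forward orbit stays $\varepsilon$-close to that of $y$ and whose backward orbit stays $\varepsilon$-close to that of $y'$.
\end{enumerate}
\end{theorem}

The next notion describes the quotient systems that we will use.

\begin{definition}
Let $B$ be a closed aspherical manifold of positive dimension and let $\pi_1(M)\ra\Gamma=\pi_1(B)$ be an epimorphism with kernel $K$. We call $B$ a base for $f$ if $f_\#(K)=K$ and the covering $\hM\ra M$ associated to $K$ has the homotopy type of a finite complex. The base is untwisted if a finite index subgroup of $\Gamma$ acts on $\hM$ by maps homotopic to the identity.
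\end{definition}

Let $B$ be a base. A lift $\hf:\hM\ra\hM$ of $f$ determines an automorphism $\varphi$ of $\Gamma$ by $\hf\gamma=\varphi(\gamma)\hf$. Its class $[\varphi]\in\Out(\Gamma)$ does not depend on the lift. Choose a map $\beta:B\ra B$ with a lift $\tilde\beta$ to the universal covering such that $\tilde\beta\gamma=\varphi(\gamma)\tilde\beta$.

For $n\geq1$, the lifts of $f^n$ to $\hM$ are the maps $g=\gamma\hf^n$ with $\gamma\in\Gamma$. To such a $g$ we attach
\begin{itemize}
\item the set $F(g)\subseteq\Fix(f^n)$, which is the image of $\Fix(g)$ in $M$;
\item the lift $g_B=\gamma\tilde\beta^n$ of $\beta^n$ and the index $i(g)$ of the fixed point class of $\beta^n$ that it defines, where $i(g)=0$ if $g_B$ has no fixed point;
\item the number $L(g)=\sum_q(-1)^q{\rm Tr}\,(g_\ast:H_q(\hM;\Q)\ra H_q(\hM;\Q))$.
\end{itemize}
Each $F(g)$ is a union of Nielsen classes. As $g$ runs through the $\Gamma$-conjugacy classes of lifts, these sets partition $\Fix(f^n)$, see \cite{Ji}.

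\begin{theorem}[Product formula, see \cite{PS}]\label{productformula}
The fixed point index of $F(g)$ equals $i(g)L(g)$.
\end{theorem}

The form proved in \cite{PS} concerns a fibre map of a fibration whose base and fibre have the homotopy type of finite complexes. It says that the Reidemeister trace is the sum, over the fixed point classes of the base map, of the index of the class times the image of the Reidemeister trace of the corresponding map of the fibre. To obtain Theorem~\ref{productformula}, turn the classifying map $M\ra B$ into a fibration with fibre $\hM$, turn $f$ into a fibre map over $\beta$, and add the coefficients lying over the class of $g_B$.

\section{The positive part and the size of a fixed point class}
Let $x\in\Fix(f^n)$, and let $D_u$ and $D_s$ be the restrictions of $D_xf^n$ to $E^u$ and $E^s$. All eigenvalues of $D_s$ and $D_u^{-1}$ have modulus less than $1$, so $\det(I-D_s)$ and $\det(I-D_u^{-1})$ are positive. Hence
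\begin{equation}\label{sign}
\ind(f^n,x)={\rm sign}\,\big(\det(I-D_u)\det(I-D_s)\big)=(-1)^u\,{\rm sign}\det(D_u).
\end{equation}
The orientation covering of $E^u$ is thus the analogue of the positive part in \cite{DD}.

\begin{definition}
We call $f$ positive if $E^u$ and $E^s$ are oriented and $Df$ preserves both orientations.
\end{definition}

A finitely generated group has only finitely many subgroups of a given index. So for each finite covering $M'\ra M$, some power of $f$ lifts to $M'$. A base for $f$ gives a base for this lift, with group the image of $\pi_1(M')$ in $\Gamma$. If $[\varphi]$ has finite order, or if $B$ is a surface and $[\varphi]$ is reducible or pseudo-Anosov, then the same holds for the new base.

\begin{lemma}\label{reduction}
Let $B$ be a base for $f$. After passing to a finite covering and a power, we may assume that $f$ is positive and that $B$ is oriented. If the base is untwisted, we may also assume that $\Gamma$ acts trivially on $H_\ast(\hM;\Q)$.
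\end{lemma}
\begin{proof}
Take the regular covering $M'$ defined by the orientation characters of $E^u$, $E^s$ and $B$. The square of a lift of a power of $f$ is positive. The new space $\hM'$ is a finite regular covering of $\hM$. If an element of the new group $\Gamma'$ acts on $\hM$ by a map homotopic to the identity, then on $\hM'$ it is homotopic to a deck transformation of $\hM'\ra\hM$. In the untwisted case $\Gamma'$ therefore acts on $H_\ast(\hM';\Q)$ through a finite group. We pass to the kernel of this action, which does not change $\hM'$.
\end{proof}

\begin{proposition}\label{count}
Let $f$ be positive and let $B$ be a base for $f$. For every lift $g$ of a positive power of $f$,
\[\#F(g)=(-1)^u\,i(g)\,L(g).\]
In particular, if $g$ has a fixed point, then so has $g_B$.
\end{proposition}
\begin{proof}
By \eqref{sign}, every point of $F(g)$ has index $(-1)^u$. Now apply Theorem~\ref{productformula}.
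\end{proof}

\section{Bases on which the map has finite order}
In this section we show that $[\varphi]$ cannot have finite order. For $B=S^1$ this is the argument of Hirsch \cite{Hi}. We give $\hM$ the lifted Riemannian metric.

\begin{lemma}\label{bounded}
Suppose that $f$ is positive and that $\hf$ commutes with $\Gamma$. Then
\begin{equation}\label{euler}
\#\Fix(f^n)=|\chi(B)\,L(\hf^n)|\qquad(n\geq1),
\end{equation}
and there is an $R$ such that $d(\hf^nx,x)\leq R$ for all $x\in\hM$ and $n\in\Z$.
\end{lemma}
\begin{proof}
We can take for $\beta$ and $\tilde\beta$ the identity maps. For $g=\gamma\hf^n$ we then have $g_B=\gamma$, which has no fixed point unless $\gamma=1$, and $i(\hf^n)=\chi(B)$. Proposition~\ref{count} gives \eqref{euler}. It also shows that every lift of a point of $\Fix(f^n)$ is fixed by $\hf^n$.

Choose $\varepsilon>0$ so small that two $\varepsilon$-close orbit segments in $M$ lift to $\varepsilon$-close orbit segments in $\hM$. By the Anosov closing lemma there is a $\delta>0$ such that, whenever $d(f^my,y)<\delta$, the segment $y,\ldots,f^my$ is $\varepsilon$-close to an orbit of period $m$. That orbit lifts to closed orbits. Hence $d(\hf^m\hat y,\hat y)\leq2\varepsilon$ for every lift $\hat y$ of $y$.

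Cover $M$ by $r$ sets of diameter less than $\delta$. Let $D=\sup_x d(\hf x,x)$, which is finite because $\hf$ commutes with $\Gamma$. Given a finite orbit segment, choose one of the $r$ sets containing its initial point, jump to the last visit of the segment to this set, take one more step if the segment has not ended, and repeat. No set is used twice, so there are at most $r$ rounds. Each round moves the lifted orbit by at most $2\varepsilon+D$. We can therefore take $R=r(2\varepsilon+D)$.
\end{proof}

The next lemma is a version for infinite coverings of a phenomenon that is familiar from \cite{RS,SW}: the growth rate $e^h$ can only occur in degree $u$. The spaces $H^k(\hM;\R)$ are finite dimensional, and by Poincar\'e duality so are the spaces $H^k_c(\hM;\R)$.

\begin{lemma}\label{gap}
Under the assumptions of Lemma~\ref{bounded}, let $k\neq u$. Then all eigenvalues of $\hf^\ast$ on $H^k(\hM;\R)$ and on $H^k_c(\hM;\R)$ have modulus less than $e^h$.
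\end{lemma}
\begin{proof}
There are $c>0$ and $\tau<1$ such that $u$ of the singular values of $D_xf^n$ are at least $c\tau^{-n}$, while the others are at most $c^{-1}\tau^n$. Hence $\|\Lambda^kD_xf^n\|\leq C\tau^n\|\Lambda^uD_xf^n\|$. Kozlovski's formula \cite{Ko} for $C^\infty$ maps states that
\[h=\lim_{n\ra\infty}\frac1n\log\int_M\max_j\|\Lambda^jD_xf^n\|\,dx.\]
So $I_n=\int_M\|\Lambda^kD_xf^n\|\,dx$ has exponential growth rate at most $h+\log\tau<h$.

Let $\omega$ and $\eta$ be closed forms on $\hM$ of degrees $k$ and $\dim M-k$, one of which has compact support. By Lemma~\ref{bounded}, the support of $(\hf^n)^\ast\omega\wedge\eta$ and its image under $\hf^n$ lie in a compact set that does not depend on $n$. Therefore
\[\Big|\int_{\hM}(\hf^n)^\ast\omega\wedge\eta\,\Big|\leq C(\omega,\eta)\,I_n.\]
By Poincar\'e duality, these integrals give all matrix coefficients of $(\hf^\ast)^n$ on the two spaces.
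\end{proof}

\begin{theorem}\label{finiteorder}
If $B$ is a base for an Anosov diffeomorphism, then $[\varphi]$ has infinite order in $\Out(\Gamma)$.
\end{theorem}
\begin{proof}
Suppose not. By Lemma~\ref{reduction} and a further passage to a power, we may assume that $f$ is positive, that $B$ is oriented and that $\hf$ commutes with $\Gamma$. The numbers $\#\Fix(f^n)$ have exponential growth rate $h$. By \eqref{euler}, $\hf^\ast$ has an eigenvalue $\mu$ with $|\mu|\geq e^h$ on some $V=H^q(\hM;\R)$.

Let $b=\dim B$. We have $H_c^\ast(\hM;\R)=H^\ast(M;\R\Gamma)$, and the spectral sequence of the covering reads
\[E_2^{p,j}=H^p\big(\Gamma;H^j(\hM;\R)\otimes\R\Gamma\big)\ \Longrightarrow\ H_c^{p+j}(\hM;\R).\]
The coefficient module, with its diagonal action, is a free $\R\Gamma$-module. By Poincar\'e duality for $B$, the group $E_2^{p,j}$ vanishes for $p\neq b$, and $E_2^{b,j}$ is the space of coinvariants, which is $H^j(\hM;\R)$. We obtain an isomorphism $H_c^{q+b}(\hM;\R)\cong V$. It commutes with $\hf^\ast$, because $\hf$ commutes with $\Gamma$. Thus $\mu$ is an eigenvalue both on $H^q$ and on $H_c^{q+b}$. Lemma~\ref{gap} gives $q=u=q+b$, which contradicts $b>0$.
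\end{proof}

\section{Surfaces as bases}
Now let the base be a closed orientable surface $\Sigma$ of genus at least two. Then $[\varphi]$ is a mapping class, which has finite order, is reducible, or is pseudo-Anosov \cite{FLP}. The first case has just been excluded.

\begin{proposition}\label{reducible}
If $[\varphi]$ is reducible, then $f$ is not transitive.
\end{proposition}
\begin{proof}
We may assume that $f$ is positive. A separating curve lifts to non-separating curves in a suitable double covering. After passing to a covering and a power, we can thus represent $[\varphi]$ by a homeomorphism $\beta$ that is the identity on an annulus around a non-separating curve. Let $a:\Sigma\ra\R/\Z$ send the complement of the annulus to $0$, and send each arc crossing the annulus once around the circle. Then $a\beta=a$, and $a$ induces a non-zero homomorphism $\alpha:\Gamma\ra\Z$. Lift $a$ to $\tilde a:\widetilde\Sigma\ra\R$, choose $\tilde\beta$ with $\tilde a\tilde\beta=\tilde a$, and choose $\hf$ accordingly. Then $\alpha\varphi=\alpha$. If $\gamma\hf^n$ has a fixed point, then so has $\gamma\tilde\beta^n$ by Proposition~\ref{count}, and hence $\alpha(\gamma)=0$.

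Choose a smooth $t:\hM\ra\R$ with $t(\gamma x)=t(x)+\alpha(\gamma)$. The function $t\hf-t$ descends to $M$, and we have just shown that its sum along every periodic orbit is zero. Suppose that $f$ is transitive. By the Liv\v sic theorem \cite[\S19.2]{KH}, $t\hf-t=vf-v$ for a continuous function $v$ on $M$. Then $t-v$ induces a continuous $f$-invariant map $M\ra\R/\Z$, which must be constant. As $\hM$ is connected, $t-v$ is constant. This contradicts $\alpha\neq0$.
\end{proof}

Suppose next that $[\varphi]$ is represented by a pseudo-Anosov homeomorphism $\beta$ with dilatation $\lambda>1$. We recall some standard facts \cite{FLP,Ha}. The two transverse measures define $\Gamma$-invariant pseudo-metrics $d_u$ and $d_s$ on $\widetilde\Sigma$. The map $\tilde\beta$ multiplies $d_u$ by $\lambda$ and $d_s$ by $\lambda^{-1}$, and $d_u+d_s$ is a proper metric inducing the topology. In particular, each lift of $\beta^n$ has at most one fixed point. A regular fixed point has index $\pm1$, and a singularity with $k$ unstable prongs, all of them fixed, has index $1-k$. Finally, $\#\Fix(\beta^n)\sim\lambda^n$, and these sets become equidistributed with respect to the normalized product $\nu$ of the transverse measures, which is ergodic.

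Let $\Omega\subseteq M$ be the closure of the set of periodic points of $f$. The following lemma combines Proposition~\ref{count} with Handel's global shadowing argument \cite{Ha}.

\begin{lemma}\label{semiconj}
If $f$ is positive, then there is a continuous map $\theta:\Omega\ra\Sigma$ with $\theta f=\beta\theta$, such that for every $q\in\Fix(\beta^n)$
\[\Fix(f^n)\cap\theta^{-1}(q)=F(g),\]
where $g$ is a lift of $f^n$ for which $g_B$ fixes a lift of $q$.
\end{lemma}
\begin{proof}
Choose a continuous $\Gamma$-equivariant map $c:\hM\ra\widetilde\Sigma$. By equivariance and compactness, $c\hf^{\pm1}$ and $\tilde\beta^{\pm1}c$ are at distance at most some $C$. For $x\in\hM$ and $y\in\widetilde\Sigma$ put
\[a_n=d_u(\tilde\beta^ny,c\hf^nx),\qquad b_n=d_s(\tilde\beta^ny,c\hf^nx)\qquad(n\in\Z).\]
We say that $y$ shadows $x$ if both sequences are bounded. Since $a_{n+1}\geq\lambda a_n-C$ and $b_{n-1}\geq\lambda b_n-C$, they are then bounded by $C/(\lambda-1)$. At most one point shadows a given $x$. The uniform bound and properness show that the set of shadowed points is closed, and that the shadowing point depends continuously on $x$.

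If $x$ is fixed by $g$, then $g_B$ has a fixed point $y$ by Proposition~\ref{count}. The sequences $a_n$ and $b_n$ are periodic for this pair, so $y$ shadows $x$. Hence all points above $\Omega$ are shadowed. The shadowing map is $\Gamma$-equivariant and intertwines $\hf$ with $\tilde\beta$, so it descends to a map $\theta$. It sends $\Fix(g)$ to the unique fixed point of $g_B$, which gives the last assertion.
\end{proof}

We now compare the periodic points above a singularity with the number of ways in which an orbit can pass by that singularity.

\begin{proposition}\label{pA}
If the base $\Sigma$ is untwisted, then $[\varphi]$ is not pseudo-Anosov.
\end{proposition}
\begin{proof}
Suppose that it is. By Lemma~\ref{reduction}, we may assume that $f$ is positive and that $\Gamma$ acts trivially on $H_\ast(\hM;\Q)$. Then $L(g)$ has the same value $L_n$ for all lifts $g$ of $f^n$. Since the genus is at least two, $\beta$ has a singularity $p$ with $k\geq3$ unstable prongs. After passing to a power, $\beta$ fixes all singularities and all prongs. Put $Y=\theta^{-1}(p)$. This set is locally maximal, because $\Omega$ is locally maximal for $f$ and $\{p\}$ is locally maximal for $\beta$. We pass to a further power so that Theorem~\ref{Bowen} applies to $M$, and also to $Y$, which Step 1 shows to be non-empty.

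\medskip
\noindent{\em Step 1: counting pieces.} By Proposition~\ref{count} and Lemma~\ref{semiconj},
\begin{equation}\label{fibre}
\#\big(\Fix(f^n)\cap\theta^{-1}(q)\big)=|\ind(\beta^n,q)|\,|L_n|\qquad\mbox{for all }q\in\Fix(\beta^n).
\end{equation}
Let $Z_1,\ldots,Z_m$ be the pieces of $M$ of entropy $h$, and let $\mu_1,\ldots,\mu_m$ be their measures of maximal entropy. Then $\#\Fix(f^n)\sim me^{nh}$. Summing \eqref{fibre} over $q$ gives
\[|L_n|\sim m\,e^{n\kappa},\qquad\mbox{where }\kappa=h-\log\lambda.\]
The equidistribution statements for $f$ and $\beta$, together with \eqref{fibre}, give $\frac1m\sum_i\theta_\ast\mu_i=\nu$. Since $\nu$ is ergodic,
\begin{equation}\label{push}
\theta_\ast\mu_i=\nu\qquad(1\leq i\leq m).
\end{equation}
Taking $q=p$ in \eqref{fibre}, we get $\#(\Fix(f^n)\cap Y)\sim(k-1)m\,e^{n\kappa}$. By Theorem~\ref{Bowen}, $h(Y)=\kappa$ and $Y$ has exactly $(k-1)m$ pieces of entropy $\kappa$. We call these the top pieces of $Y$. We will reach a contradiction by showing that each of the $m$ disjoint sets $Z_i$ contains at least $k$ top pieces.

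\medskip

Fix $Z=Z_i$ and $\mu=\mu_i$. A small neighbourhood of $p$ is a union of $2k$ closed sectors $S(a,b)$, each bounded by an unstable prong $a$ and a stable prong $b$. The pairs $(a,b)$ that occur are the edges of a cycle of length $2k$, whose vertices are the prongs. Each sector has coordinates $(\xi,\eta)\in[0,\delta]^2$, with $\xi$ measured along $a$, in which $\beta(\xi,\eta)=(\lambda\xi,\eta/\lambda)$ for $\xi\leq\delta/\lambda$ and $\nu$ is a multiple of $d\xi\,d\eta$. Let $Y(a,b)$ be the set of points of $Y\cap Z$ that are limits of points $y\in Z$ with $\theta(y)$ in the interior of $S(a,b)$. This set is compact and invariant.

\medskip
\noindent{\em Step 2: every $Y(a,b)$ contains a top piece.} Consider the rectangle
\[R_n=\{0<\xi<\delta\lambda^{-n},\ 0<\eta<\delta\}\subseteq S(a,b).\]
By \eqref{push}, $\mu(\theta^{-1}R_n)=c\lambda^{-n}$ with $c>0$. Let $E_n$ be a maximal $(n,\varepsilon)$-separated subset of $Z\cap\theta^{-1}R_n$, for a small fixed $\varepsilon$. Theorem~\ref{Bowen}(3) gives
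\[\#E_n\geq c'\lambda^{-n}e^{nh}=c'e^{n\kappa}\]
with $c'>0$. Let $\sigma$ be a weak limit point of the measures $\frac{1}{n\#E_n}\sum_{x\in E_n}\sum_{j<n}\delta_{f^jx}$. By Misiurewicz's proof of the variational principle \cite[\S4.5]{KH}, $\sigma$ is invariant and has entropy at least $\kappa$.

For $x\in E_n$ and $0\leq j<n$, the point $\theta(f^jx)$ lies in the interior of $S(a,b)$, with $\xi<\delta\lambda^{j-n}$ and $\eta<\delta\lambda^{-j}$. By compactness, any given neighbourhood of $Y(a,b)$ therefore contains $f^jx$ for all but a bounded number of these $j$, with a bound independent of $n$ and $x$. So $\sigma$ is carried by $Y(a,b)$. Since $h(Y)=\kappa$, some ergodic component of $\sigma$ is the measure of maximal entropy of a top piece. Its support is that piece, which thus lies in $Y(a,b)$.

\medskip
\noindent{\em Step 3: a point lies in at most two of the sets $Y(a,b)$.} Suppose that $x\in Y(a,b)\cap Y(a',b')$. We claim that $(a,b')$ is an edge of the cycle. Take $\varepsilon'>0$ much smaller than $\delta/\lambda$. Choose $y,y'\in Z$ very close to $x$, with $\theta(y)$ and $\theta(y')$ in the interiors of $S(a,b)$ and $S(a',b')$. By Theorem~\ref{Bowen}(4) and uniform continuity of $\theta$, there is a $z\in Z$ such that the forward orbit of $\theta(z)$ stays $\varepsilon'$-close to that of $\theta(y)$, and its backward orbit stays $\varepsilon'$-close to that of $\theta(y')$.

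Let $S(a'',b'')$ be a sector containing $\theta(z)$. Let $j\geq0$ be the first time at which the $\xi$-coordinate of $\beta^j\theta(y)$ is at least $\delta/(4\lambda)$. Up to this time the orbit of $\theta(z)$ remains in $S(a'',b'')$. At time $j$ it is very close to a point of the prong $a$ at distance at least $\delta/(4\lambda)$ from $p$. Only the two sectors bounded by $a$ come this close to such a point, so $a''=a$. The same argument for the backward orbit gives $b''=b'$, and the claim follows.

Thus the edges $(a,b)$ with $x\in Y(a,b)$ lie in a complete bipartite subgraph of a cycle of length $2k\geq6$. Such a subgraph has at most two edges.

\medskip

By Steps 2 and 3, each of the $2k$ sets $Y(a,b)$ contains a top piece, and no top piece lies in more than two of them. Hence $Z$ contains at least $k$ top pieces. So $Y$ has at least $km$ top pieces, contrary to Step 1.
\end{proof}

Theorem~\ref{finiteorder} and Propositions~\ref{reducible} and~\ref{pA} together give the following result.

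\begin{theorem}\label{surface}
If a closed orientable surface of genus at least two is an untwisted base for an Anosov diffeomorphism $f$, then $[\varphi]$ is reducible of infinite order and $f$ is not transitive.
\end{theorem}

\section{Products and locally homogeneous manifolds}\label{sec:main}
To apply these results, we have to find a base for a power of an arbitrary diffeomorphism.

\begin{lemma}\label{factor}
Let $B$ be a closed aspherical manifold of positive dimension whose fundamental group $\Gamma$ has trivial centre and is not a non-trivial direct product. Let $N$ be a closed manifold and let $f$ be a homotopy self-equivalence of $B\times N$. Then a power of $f_\#$ preserves $K=\pi_1(N)$.
\end{lemma}
\begin{proof}
Choose $j>0$ such that $f^j$ acts trivially on the finite group $H_\ast(B\times N;\Z/2)$. Let $\psi=f_\#^{\pm j}$ and let $P:\Gamma\times K\ra\Gamma$ be the projection. The self-map of $B$ corresponding to $P\psi|_\Gamma$ has odd degree, so $P\psi(\Gamma)\neq1$. The subgroups $P\psi(\Gamma)$ and $P\psi(K)$ commute and generate $\Gamma$. Their intersection is central, hence trivial, so $\Gamma$ is their direct product. It follows that $P\psi(K)=1$, that is, $\psi(K)\subseteq K$. As this holds for both signs, $f_\#^j(K)=K$.
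\end{proof}

\begin{theorem}\label{products}
Let $N$ be any closed manifold.
\begin{enumerate}
\item If $B$ is as in Lemma~\ref{factor} and $\Out(\pi_1(B))$ is finite, then $B\times N$ has no Anosov diffeomorphism.
\item Let $B$ be a closed manifold of dimension at least two that is negatively curved or locally symmetric of non-compact type. Then $B\times N$ has no transitive Anosov diffeomorphism. If $B$ is not finitely covered by a product of one or more surfaces, then $B\times N$ has no Anosov diffeomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
If $B$ is as in Lemma~\ref{factor}, then it is a base for a power of any diffeomorphism of $B\times N$. This base is untwisted, since $\hM=\widetilde B\times N$. So (1) follows from Theorem~\ref{finiteorder}.

For (2), a locally symmetric $B$ is finitely covered by a product of irreducible ones. We keep one factor, which we choose not to be a surface if possible, and absorb the others in $N$. We may thus assume that $B$ is orientable and either negatively curved or irreducible. Lemma~\ref{factor} then applies, by Preissmann's theorem and the Borel density theorem respectively. If $\dim B\geq3$, then $\Out(\pi_1(B))$ is finite, by \cite[5.4.A]{Gr} or by Mostow rigidity, and we apply (1). If $\dim B=2$, we apply Theorem~\ref{surface}.
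\end{proof}

For the locally homogeneous case, let $X$ be a contractible homogeneous Riemannian manifold. The identity component $G$ of $\Isom(X)$ has finite index. The point stabilizers are maximal compact subgroups of $G$, so $G$ has no non-trivial compact normal subgroup. In particular its nilradical $U$ is simply connected. Let $A$ be the largest amenable closed normal subgroup of $G$. Then $S=G/A$ is a product of non-compact simple groups with trivial centre.

Let $\pi$ be a torsion-free cocompact lattice in $G$. We use three known facts.
\begin{itemize}
\item The image of $\pi$ in $S$ is a cocompact lattice, by theorems of Auslander and Borel \cite[Chapters 5 and 8]{Ra}; see also \cite{Ge}.
\item The group $P=\pi\cap A$ is virtually polycyclic. Indeed, discrete subgroups of the connected amenable group $A^0$ are virtually polycyclic \cite{Mi}, and $A/A^0$ is finitely generated abelian.
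\item The group $\pi\cap U$ is a lattice in $U$. This is Mostow's theorem for connected Lie groups without non-trivial compact connected semisimple normal subgroups \cite{Mo,Ge}.
\end{itemize}
By Borel density, $P$ is the largest amenable normal subgroup of $\pi$, so it is characteristic. After passing to a subgroup of finite index, we have
\[\pi/P=\Gamma_1\times\cdots\times\Gamma_r,\qquad S=S_1\times\cdots\times S_r,\]
where $\Gamma_i$ is a torsion-free irreducible cocompact lattice in $S_i$ and $r\geq0$. If $r\geq1$, let $K$ be the kernel of $\pi\ra\Gamma_1$. It is an extension of groups with finite classifying complexes, so it has one as well.

\begin{lemma}\label{untwisted}
Suppose that $r\geq1$ and that an automorphism $\psi$ of $\pi$ preserves $K$ and induces an element $[\varphi]$ of infinite order in $\Out(\Gamma_1)$. Then $S_1={\rm PSL}_2(\R)$, the Lie algebra of $G$ has an ideal isomorphic to $\mathfrak{sl}_2(\R)$, and $\pi\ra\Out(K)$ has finite image.
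\end{lemma}
\begin{proof}
By Mostow rigidity, $S_1={\rm PSL}_2(\R)$. Let $\mathfrak s\cong\mathfrak{sl}_2(\R)$ be the corresponding factor of a Levi subalgebra, and let $\mathfrak u$ and $\mathfrak r$ be the nilradical and the radical of the Lie algebra $\mathfrak g$ of $G$.

Suppose first that $[\mathfrak s,\mathfrak u]\neq0$. For an invertible linear map $T$, let $\spr(T)$ be the logarithm of the ratio of the largest and the smallest modulus of its eigenvalues. The algebra $\mathfrak g/\mathfrak u$ is the direct sum of $\mathfrak s$ and a complementary ideal. So some composition factor of the complexification of $\mathfrak u$ is a tensor product $W\otimes W'$, where $W$ is a non-trivial irreducible $\mathfrak s$-module and $W'$ is a module over that ideal. If $\gamma\in\pi$ has image $\gamma_1\in\Gamma_1$, with hyperbolic translation length $\ell(\gamma_1)$, it follows that
\[\spr(\Ad\,\gamma|_{\mathfrak u})\geq(\dim W-1)\,\ell(\gamma_1)\geq\ell(\gamma_1).\]
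The Fitting subgroup of $P$ is finitely generated, torsion-free, nilpotent and characteristic in $\pi$, and it contains $\pi\cap U$. Let $\rho$ be the conjugation representation of $\pi$ on its real Mal'cev Lie algebra. Then $\rho$ contains $\Ad|_{\mathfrak u}$ as a subrepresentation, and $\rho\psi$ is conjugate to $\rho$. Hence
\[\ell(\varphi^j(\gamma_1))\leq\spr\,\rho(\psi^j(\gamma))=\spr\,\rho(\gamma)\qquad\mbox{for all }j.\]
Only finitely many closed geodesics have length below a given bound, so every conjugacy class of $\Gamma_1$ has a finite orbit under $[\varphi]$. A mapping class with this property has finite order, contrary to our assumption.

So $[\mathfrak s,\mathfrak u]=0$. By complete reducibility, $[\mathfrak s,\mathfrak r]=[\mathfrak s,[\mathfrak s,\mathfrak r]]\subseteq[\mathfrak s,\mathfrak u]=0$, and therefore $\mathfrak s$ is an ideal of $\mathfrak g$. Let $H$ be the connected subgroup with Lie algebra $\mathfrak s$, and let $G'$ be the kernel of $G\ra S_1$. Then $G=HG'$, and $H$ centralizes $G'$. So each element of $\pi$ acts on $K$ in the same way as some element of the normalizer $J$ of $K$ in $G'$. As $K$ is a cocompact lattice in $G'$, the Lie group $J/K$ is compact. Hence $J^0K$ has finite index in $J$. The connected group $J^0$ centralizes the discrete group $K$, so the image of $J$ in $\Out(K)$ is finite.
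\end{proof}

\begin{theorem}\label{nilpotent}
Let $X$ be a contractible homogeneous Riemannian manifold, and let $M$ be a closed aspherical manifold whose fundamental group is isomorphic to a discrete cocompact subgroup of $\Isom(X)$. Let $f$ be an Anosov diffeomorphism of $M$. Assume that $f$ is transitive, or that the Lie algebra of $\Isom(X)$ has no ideal isomorphic to $\mathfrak{sl}_2(\R)$. Then $\pi_1(M)$ is virtually nilpotent.
\end{theorem}
\begin{proof}
After passing to a finite covering and a power, we may assume that $\pi_1(M)$ is a group $\pi$ as above. Suppose that $r\geq1$, and let $B_i$ be the locally symmetric space of $\Gamma_i$. The automorphism $f_\#$ preserves $P$, so it induces a homotopy self-equivalence of $B_1\times\cdots\times B_r$. By Lemma~\ref{factor}, a power of $f_\#$ preserves $K$. Since $\hM$ is a classifying space for $K$, the manifold $B_1$ is a base for this power.

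By Theorem~\ref{finiteorder}, $[\varphi]$ has infinite order. Lemma~\ref{untwisted} now shows that $\mathfrak{sl}_2(\R)$ occurs as an ideal, that $B_1$ is a closed orientable hyperbolic surface, and that a finite index subgroup of $\Gamma_1$ acts on $\hM$ by maps inducing inner automorphisms of $K$. These maps are homotopic to the identity, so the base is untwisted. By Theorem~\ref{surface}, $f$ is not transitive. Both alternatives in our assumption fail, and we conclude that $r=0$.

Thus $\pi$ is virtually polycyclic, which is the case considered in \cite{Hi}. For completeness we finish the argument. After passing to a subgroup of finite index and a power, the quotient of $\pi$ by its Fitting subgroup is $\Z^b$ for some $b$, and $f_\#$ acts trivially on this quotient. This follows from the rigidity of tori in the algebraic hull; see the proof of the main theorem of \cite{De}. If $b>0$, then the torus $T^b$ is a base with $[\varphi]=1$, which contradicts Theorem~\ref{finiteorder}. So $b=0$ and $\pi$ is nilpotent.
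\end{proof}

The universal covering of a closed locally homogeneous Riemannian manifold is homogeneous. Theorems~\ref{nilpotent} and~\ref{FM} therefore give our main result.

\begin{corollary}\label{main}
A transitive Anosov diffeomorphism of a closed aspherical locally homogeneous Riemannian manifold $M$ is topologically conjugate to a hyperbolic affine diffeomorphism of an infra-nilmanifold. If $\mathfrak{sl}_2(\R)$ is not an ideal in the Lie algebra of $\Isom(\widetilde M)$, then the same holds for every Anosov diffeomorphism of $M$.
\end{corollary}

\begin{remark}
The proofs show what a remaining counterexample among these manifolds would look like. It would be non-transitive, every $\Gamma_i$ would be a surface group, and a power of the map would induce a reducible class of infinite order on each of them. We have not ruled this out, and we do not expect a count of periodic points alone to do so. Indeed, the connected sum of a DA attractor and a DA repeller is an Axiom A diffeomorphism of the surface of genus two, in a reducible class, all of whose periodic points are saddles. No non-transitive Anosov diffeomorphism is known to us on any manifold.
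\end{remark}

\section{Some examples}
Each of the following manifolds has a self-map whose Lefschetz numbers have constant sign and grow exponentially, as they would for a positive Anosov diffeomorphism.

\medskip

Let $\Sigma$ be a double covering of $T^2$ branched over two periodic points of a hyperbolic automorphism. A power of this automorphism lifts to a pseudo-Anosov map $\beta$ of $\Sigma$ that preserves the orientations of its foliations and fixes all prongs. There are two singularities, each with $k=4$. Let $A\in{\rm SL}_n(\Z)$ be hyperbolic with positive eigenvalues. For every iterate of $\beta\times A$ on $\Sigma\times T^n$, all essential fixed point classes have indices of the same sign, with absolute value $1$ or $3$. So even Proposition~\ref{count} gives no sign obstruction. In the proof of Proposition~\ref{pA} we have $m=1$, and there would be three top pieces above a singularity, whereas its eight sectors require four. Hence $\beta\times A$ is not homotopic to an Anosov diffeomorphism. By Theorem~\ref{products}, $\Sigma\times T^n$ has no transitive Anosov diffeomorphism in any homotopy class.

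\medskip

Next, let $B$ be a closed hyperbolic $4$-manifold. Every hyperbolic $A\in{\rm SL}_2(\Z)$ with positive trace is induced on $H_3$ by a diffeomorphism of $S^3\times S^3$, built from quaternion multiplication. The iterates of its product with the identity of $B$ have Lefschetz numbers $\chi(B)(2-{\rm Tr}\,A^n)$. Theorem~\ref{products} shows that $B\times S^3\times S^3$ has no Anosov diffeomorphism, and it needs no information on the corresponding problem for $S^3\times S^3$.

\medskip

Finally, let $\mathcal O\cong\Z^4$ be an order in an indefinite quaternion division algebra over $\Q$, and let $\Gamma$ be a torsion-free subgroup of finite index in its group of units of norm one. Left multiplication defines a $T^4$-bundle $M$ over the hyperbolic surface $\Sigma=\Gamma\backslash{\mathbb H}^2$. Its fundamental group $\mathcal O\rtimes\Gamma$ is a cocompact lattice in $\R^4\rtimes{\rm SL}_2(\R)$, and $M$ is not finitely covered by a product of a torus and a surface. Right multiplication by a unit of norm one with eigenvalues $\mu>1$ and $\mu^{-1}$ gives a diffeomorphism of $M$ that is hyperbolic on each fibre. Its iterates have Lefschetz numbers $\chi(\Sigma)(2-\mu^n-\mu^{-n})^2$. Here $\mathfrak{sl}_2(\R)$ acts non-trivially on the nilradical. By the first part of the proof of Lemma~\ref{untwisted}, every diffeomorphism of $M$ induces a mapping class of finite order on $\Sigma$. By Theorem~\ref{finiteorder}, $M$ has no Anosov diffeomorphism.

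\end{document}
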